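# Almost all non-compact Shimura varieties are of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that only finitely many non-compact quotients of bounded symmetric domains by irreducible congruence lattices fail to be of general type. The domain, its dimension and the ground field all vary, and torsion is allowed. For a fixed domain the result also covers compact quotients, and the canonical volume of a smooth model is asymptotic to the covolume.

## 1. Introduction

The moduli space of $(1,3)$-polarized abelian surfaces with a level $2$ structure is birational to the Barth–Nieto quintic, which has a Calabi–Yau model. Gritsenko and Hulek [GH] explained this by a special cusp form, and used the same form to show that level $3$ gives a variety of general type. We show that, among all modular varieties, examples of the first kind form a finite list.

Let $D$ be a bounded symmetric domain of dimension $n$, and let $G$ be the identity component of its group $\operatorname{Aut}(D)$ of biholomorphisms. We call a lattice $\Gamma\subset\operatorname{Aut}(D)$ irreducible, arithmetic or congruence if $\Gamma\cap G$ is so. All lattices in $\operatorname{Aut}(D)$ below are arithmetic.

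Put $X=\Gamma\backslash D$ and let $Y$ be a smooth projective model of $X$. Then $X$ is *of general type* if $\operatorname{vol}(K_Y)=\limsup n!\,h^0(mK_Y)/m^n$ is positive. Let $dV$ be the Bergman volume form and $\omega$ the corresponding Chern form of $K_D$. Put $\deg X=\int_X\omega^n$.

**Main Theorem.** *Up to isomorphism, there are only finitely many pairs $(D,\Gamma)$, with $\Gamma$ an irreducible non-cocompact congruence lattice, for which $\Gamma\backslash D$ is not of general type.*

There are finitely many domains of each dimension, so this follows from the next two theorems.

**Theorem 1.** *There is an absolute constant $n_0$ such that, if $\dim D\ge n_0$, then $\Gamma\backslash D$ is of general type for every irreducible non-cocompact arithmetic lattice $\Gamma\subset \operatorname{Aut}(D)$.*

**Theorem 2.** *Fix $D$. Let $\Gamma_j\subset\operatorname{Aut}(D)$ be pairwise non-conjugate irreducible congruence lattices, cocompact or not. Then*
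$$\operatorname{vol}(K_{Y_j})/\deg X_j\longrightarrow 1 .$$
*In particular, all but finitely many $X_j$ are of general type. The congruence hypothesis can be dropped if every irreducible factor of $D$ has rank at least $2$.*

**Corollary.**

1. *Over all $g$, only finitely many polarization types $(1,d_2,\dots,d_g)$ give a moduli space of abelian varieties that is not of general type. In particular, the moduli space $\mathcal A_t$ of $(1,t)$-polarized abelian surfaces is of general type for all large $t$.*
2. *Up to scaling, only finitely many integral lattices $\Lambda$ of signature $(2,n)$, $n\geq3$, give a variety $\mathrm O^+(\Lambda)\backslash D$ that is not of general type.*
3. *Only finitely many non-compact irreducible congruence quotients are uniruled or birational to a Calabi–Yau variety.*

For (1) and (2), note that an absolutely irreducible group preserves only finitely many lattices up to scaling (Jordan–Zassenhaus).

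Products with a rational modular curve show that irreducibility is needed in the Main Theorem. Non-congruence modular curves of genus $0$ show that the congruence hypothesis is needed. We do not compute $n_0$, and Theorem 2 is not effective. For compact quotients we obtain finiteness only in each dimension separately.

### Previous results

Earlier results concern particular families.

- **Siegel varieties.** The moduli space of principally polarized abelian $g$-folds is of general type for $g\ge7$ (Tai, Freitag, Mumford). For $g=6$ it has Kodaira dimension $0$ (Wang [W]). Every polarization type gives general type for $g\geq16$ (Tai) and for $g=12$ (Horinaga–Maeda [HM2], which also gives references for the older results).
- **Siegel threefolds.** General type of $\mathcal A_t$ was known for special families of $t$, such as primes $t\ge37$ (Sankaran, Erdenberger). Borisov [Bor] proved finiteness for the finite-index subgroups of $\mathrm{Sp}_4(\mathbb Z)$.
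- **Orthogonal groups over $\mathbb Q$.** Building on work of Gritsenko, Hulek and Sankaran, Ma [Ma] proved Corollary (2) for $n\ge21$ and $n=17$, and proved general type for all $n\ge108$.
- **Other types.** There are results for Hilbert modular groups (Tsuyumine [Ts]), for certain unitary groups over imaginary quadratic fields [HMY, HM1, HM2], and for quaternionic tube domains over $\mathbb Q$ [HM2]. The genus asymptotics of Shimura curves, which is the case $n=1$ of Theorem 2, is due to Frączyk and Raimbault [FR].

Much of this work rests on constructing cusp forms of low weight by lifting. We use neither liftings nor volume formulas.

Theorem 2 combines a general inequality (Proposition 2.1) with the Benjamini–Schramm convergence theorems of [A+] and [FHR]. Li and Wang [LW] recently used [A+] to bound branch divisors of orthogonal modular varieties.

For Theorem 1 we treat cusps and fixed loci separately, as in [Ma]. At the cusps we construct a plurisubharmonic envelope. For the fixed loci we use a packing argument.

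## 2. Proof of Theorem 2

A modular form of weight $k$ will mean a $\Gamma$-invariant holomorphic section of $K_D^k$ that is holomorphic at the cusps. For $k\geq2$, let $S_k$ be the space of invariant holomorphic sections that are square-integrable on $X$. This is the finite-dimensional space of cusp forms, and its elements have bounded pointwise norm.

For an orthonormal basis $(f_i)$ of $S_k$, put $\omega_k=\frac{i}{2\pi}\partial\bar\partial\log\sum|f_i|^2$ away from the base locus.

**Proposition 2.1.** *If $S_2$ and $S_3$ are nonzero, then*
$$0\le \deg X-\operatorname{vol}(K_Y)\le 7^n\deg X-\int_X(2\omega_2+\omega_3)^n .$$

*Proof.* Choose $Y$ dominating the Baily–Borel compactification, such that the moving parts $M_2,M_3$ of the linear systems defined by $S_2,S_3$ are base point free. The bundle $K_D$ descends to an ample $\mathbb Q$-line bundle on the Baily–Borel compactification. Its pullback $L$ to $Y$ is semiample, and $L^n=\deg X$ by [Mu]. Pluricanonical forms on $Y$ are modular forms, which gives the first inequality.

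A modular form $f$ of weight $k$ is also a rational $k$-canonical form on $Y$. As such it has an order $\nu_E(f)\in\mathbb Z$ along each prime divisor $E$. Write $L=K_Y+\sum b_EE$, so that $f$ has order $\nu_E(f)+kb_E\ge0$ as a section of $kL$. If $f\in S_k$, then $\int_X|f|^{2/k}<\infty$, so $\nu_E(f)>-k$. Thus
$$\nu_E(f)\ge\max\{1-k,\lceil -kb_E\rceil\}.$$
For $f,f'\in S_2$ and $g\in S_3$ this gives the following bounds.

| $b_E$ | $(0,\frac13)$ | $[\frac13,\frac12)$ | $[\frac12,\frac23)$ | $[\frac23,\infty)$ |
|---|---|---|---|---|
| $\nu_E(ff'g)\ge$ | $0$ | $-1$ | $-3$ | $-4$ |

In each case $\nu_E(ff'g)+7b_E\ge b_E$. So the section $ff'g$ of $7L$ vanishes on $\Delta=\sum\max(b_E,0)E$. Hence $7L-\Delta-(2M_2+M_3)$ is $\mathbb Q$-effective, and
$$\operatorname{vol}(7L-\Delta)\ge(2M_2+M_3)^n=\int_X(2\omega_2+\omega_3)^n .$$

For sufficiently divisible $m$, choose a section of $6mL$ that vanishes identically on no component of $\Delta$. Multiplication by it gives an injection
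$$H^0(mL)/H^0(m(L-\Delta))\hookrightarrow H^0(7mL)/H^0(m(7L-\Delta)).$$
Therefore $L^n-\operatorname{vol}(L-\Delta)\le7^nL^n-\operatorname{vol}(7L-\Delta)$. Since $K_Y-(L-\Delta)$ is effective, the proposition follows. ∎

Call $z\in D$ *$R$-thick* if $\operatorname{dist}(z,\gamma z)>R$ for all $\gamma\in\Gamma\smallsetminus\{1\}$. The next lemma is a version of the familiar convergence of Bergman kernels in towers.

**Lemma 2.2.** *For $\varepsilon>0$ there is $R=R(D,\varepsilon)$ such that, for $k=2,3$, an $R$-thick point is not a base point of $S_k$, and $\omega_k\ge(1-\varepsilon)k\omega$ there.*

*Proof.* By homogeneity it suffices to consider a sequence of lattices for which balls $B_j$ about a fixed point, with radii tending to infinity, embed in $X_j$. Let $\mathcal K_j$ be the reproducing kernel of $S_k(\Gamma_j)$. Let $\mathcal K$ be that of the $L^2$ holomorphic sections of $K_D^k$ on $D$. Restriction to $B_j$ and Montel's theorem show that $\mathcal K_j$ is locally bounded and that $\limsup\mathcal K_j(z,z)\le\mathcal K(z,z)$.

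Conversely, let $s$ be an $L^2$ holomorphic section on $D$. Take cutoff functions $\chi_j$ supported in $B_j$, with bounded gradient, and equal to $1$ except within distance $1$ of $\partial B_j$. Then $\|\bar\partial(\chi_js)\|_{L^2}\to0$.

Apply Hörmander's estimate on $X_j$ to $(n,1)$-forms with values in $K^{k-1}$, whose curvature is $(k-1)\omega$. If there is torsion, work on a finite Galois manifold cover and average. This corrects $\chi_js$ to an element of $S_k(\Gamma_j)$, with an error tending to $0$ in $L^2$. Hence $\mathcal K_j(z,z)\to\mathcal K(z,z)$.

The kernels are holomorphic in $(z,\bar w)$ and determined by their diagonal values, so they converge with all derivatives. Finally, $\mathcal K(z,z)$ is a positive constant times $dV^k$. ∎

We use the following theorem. For pairwise non-conjugate irreducible congruence lattices in $G$ and any fixed $R$, the proportion of $R$-thick points in the quotient tends to $1$ [FHR, Theorem A]. If $G$ has property (T) and rank at least $2$, this holds without the congruence hypothesis [A+, Theorem 1.5]. Both results allow torsion.

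The theorem extends to lattices $\Gamma_j\subset\operatorname{Aut}(D)$, as follows. A lattice has finite index in its normalizer, so the theorem applies to the groups $\Gamma_j\cap G$. Take a subsequential limit in law, in the Chabauty topology, of a random $G$-conjugate of $\Gamma_j$. This is a random subgroup $H$ with $G$-invariant law and $H\cap G=1$. In particular $|H|\le[\operatorname{Aut}(D):G]$.

The expected counting measure of $H\smallsetminus\{1\}$ is therefore finite and invariant under conjugation by $G$. Conjugation orbits of unipotent one-parameter groups are polynomial, and finitely many such groups generate $G$. By Poincaré recurrence, the measure is carried by the centralizer of $G$, which is trivial. So $H=1$ almost surely, as required.

Lemma 2.2 now gives $\liminf\int_{X_j}(2\omega_2+\omega_3)^n/\deg X_j\ge7^n$. Proposition 2.1 then proves Theorem 2. ∎

## 3. Theorem 1: reduction to two propositions

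From now on $\Gamma$ is irreducible and not cocompact. Then $\mathfrak g=\operatorname{Lie}G$ has a $\Gamma$-invariant rational form $\mathfrak g_{\mathbb Q}$, which is an absolutely simple Lie algebra over a totally real field $F$ of degree $d$. No real place is compact, so
$$\mathfrak g=\mathfrak g_{\mathbb Q}\otimes_{\mathbb Q}\mathbb R=\bigoplus_v\mathfrak g_v,\qquad D=\prod_vD_v,$$
where $v$ runs over all $d$ real places. The $D_v$ have a common genus $N$, the dual Coxeter number, and $\dim D_v\le N^2$. Hence
$$n\le dN^2,\qquad Nd^2\ge\sqrt n. \tag{1}$$

We recall the Siegel domain realization at a point boundary component [Sa, Ch. III], [AMRT, Ch. III]:
$$D_v=\{(\tau,w):\Phi=\operatorname{Im}\tau-\eta(w,w)\in\Omega_v\}.$$
Here $\eta$ is a Hermitian map, and $\Omega_v$ is the symmetric cone of a Euclidean Jordan algebra $U_v\subset\mathfrak g_v$ acting by real translations in $\tau$. The Bergman volume form has density $\text{const}\cdot\det(\Phi)^{-N}$. The affine automorphisms in $G_v$ form a parabolic subgroup $Q_v$, which preserves $\Omega_v$ and is transitive on $D_v$. Put
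$$\mathcal N=\prod_v\operatorname{Ad}(G_v)\overline\Omega_v,\qquad \mathcal U=\{u\in\mathcal N\smallsetminus\{0\}:\exp u\in\Gamma\}.$$
The set $\mathcal N$ is $\operatorname{Aut}(D)$-invariant and contains the closed cone of every boundary component. Complex exponentials act on the compact dual of $D$.

Suppose $\sigma\in\operatorname{Aut}(D)$ has finite order, with eigenvalues $e^{2\pi ia_j}$, $0\le a_j<1$, on the tangent space at a fixed point. Following Reid and Tai, put $\operatorname{age}(\sigma)=\sum a_j$.

**Lemma 3.1.** *There is an absolute integer $m_0$ such that, if $\sigma$ preserves $\mathfrak g_{\mathbb Q}$ and $\operatorname{age}(\sigma)<1$, then $\sigma^{m_0}=1$ and $\operatorname{codim}\operatorname{Fix}(\sigma)<m_0$.*

*Proof.* Put $a_0=0$. Since $\mathfrak g_{\mathbb C}=\mathfrak p^+\oplus[\mathfrak p^+,\mathfrak p^-]\oplus\mathfrak p^-$, every eigenvalue of $\sigma$ on $\mathfrak g_{\mathbb C}$ is $e^{2\pi ix}$ with $x\equiv a_i-a_j$ modulo $1$.

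If $x\in[\frac14,\frac34]$, then one of $a_i,a_j$ is at least $\frac14$. At most three of the $a_i$ are that large, and fewer than $100$ exceed $\frac1{100}$. So, with at most $600$ exceptions, such $x$ lie in six arcs of length $\frac1{100}$.

By rationality, if one primitive $m$-th root of unity is an eigenvalue, then all are. These roots equidistribute as $m\to\infty$, so $m$ is absolutely bounded. This gives $m_0$. Every nonzero $a_j$ is then at least $1/m_0$, which bounds the codimension. ∎

Call a possibly singular volume form *psh* if the logarithm of its density in holomorphic coordinates is plurisubharmonic.

**Proposition A.** *Let $A>0$ and suppose $Nd^2>32A^2$. There is a $\Gamma$-invariant function $\varphi:D\to(-\infty,0]$ such that $e^\varphi dV$ is psh and the following holds. If $u\in\mathcal N$, $t\ge0$, and both $z$ and $\exp(-itu)z$ lie in $D$, then at $z$*
$$dV\le\exp(-itu)^*dV,\qquad\text{and}\qquad e^\varphi dV\le e^{-At}\exp(-itu)^*dV\quad\text{if }u\in\mathcal U .$$

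**Proposition B.** *Let $a$ be a positive integer. If $n$ is large enough in terms of $a$ alone, there is a nonzero cusp form $\Theta$ for $\Gamma$, of some weight $k$, that vanishes to order at least $ak$ along $\operatorname{Fix}(\gamma)$ for every $\gamma\in\Gamma\smallsetminus\{1\}$ of finite order and age less than $1$.*

**Proof of Theorem 1.** Take $A=12\pi m_0$ and $a=3m_0$. By (1), both propositions apply once $n$ exceeds an absolute constant. Scale $\Theta$ so that $\psi=\frac1k\log\|\Theta\|^2\le0$, and put
$$\Xi=e^{(\varphi+\psi)/3}dV .$$
This is the geometric mean of the psh volume forms $dV$, $e^\varphi dV$ and $|\Theta|^{2/k}$. So its curvature current is at least $\omega/3$.

Choose $Y$ with an open subset $Y^0$ contained in the part of $X$ over which $\Gamma$ acts freely, such that $Y\smallsetminus Y^0$ is a normal crossing divisor. We claim that the density of $\Xi$ is bounded near each smooth point of this divisor.

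Granting the claim, the logarithm of the density extends plurisubharmonically across these points, and then across the remaining set of codimension $2$. Thus $K_Y$ has a singular metric whose curvature is semipositive, and at least $\omega/3$ on $Y^0$. By Boucksom's criterion [Bou, Theorem 1.2], $K_Y$ is big.

To prove the claim, take coordinates $(q,w)$ in which the divisor is $q=0$, and write $q=e^{2\pi i\tau}$. The inclusion in $X$ lifts to a holomorphic map $f(\tau,w)$ into $D$ with $f(\tau+1,w)=\gamma f(\tau,w)$ for some $\gamma\in\Gamma$.

We use the monodromy and nilpotent orbit theorems [Sch], or equivalently the local description of toroidal compactifications [AMRT]. They give a commuting decomposition $\gamma=\sigma\exp u$, where $u\in\mathcal N$ and $\sigma$ is rational of finite order $m$. They also show that, for large $y_0$, the map
$$h(\tau,w)=\exp(-(\tau-iy_0)u)f(\tau,w)$$
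extends to a holomorphic map of $(q^{1/m},w)$ into $D$ near the origin.

We have $h(\tau+1,w)=\sigma h(\tau,w)$, so $h$ maps $\{q=0\}$ into $\operatorname{Fix}(\sigma)$. Choose coordinates at $h(0)$ in which $\sigma=\operatorname{diag}(e^{2\pi ia_j})$.

At a point $(\tau,w)$, let $W$ be the value of $f^*\exp(-itu)^*dV$ for $t=\operatorname{Im}\tau-y_0$. Since $dV$ is $G$-invariant, $W$ is a bounded multiple of
$$\bigl|\det\bigl(\partial_\tau h+u(h),\ \partial_wh\bigr)\bigr|^2\,|d\tau\,dw|^2,$$
where $u$ is regarded as a vector field. The $j$-th row of this matrix is holomorphic in $(q^{1/m},w)$, and is multiplied by $e^{2\pi ia_j}$ under $\tau\mapsto\tau+1$. It is therefore divisible by $q^{a_j}$. Together with Proposition A this gives
$$f^*\Xi\le f^*dV\le W\le C|q|^{2\operatorname{age}(\sigma)-2}|dq\,dw|^2 .$$

If $\operatorname{age}(\sigma)\ge1$, the claim follows. Otherwise $m\le m_0$ by Lemma 3.1, and there are three cases.

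- If $u\ne0$, then $mu\in\mathcal U$. Proposition A gives $f^*(e^\varphi dV)\le e^{-At/m}W\le C|q|^6W$. Hence $f^*\Xi\le C|q|^2W$.
- If $u=0$ and $\gamma\neq1$, then $f$ is at distance $O(|q|^{1/m})$ from $\operatorname{Fix}(\gamma)$. So $f^*e^\psi\le C|q|^{2a/m}\le C|q|^6$, and again $f^*\Xi\le C|q|^2W$.
- If $\gamma=1$, then $f$ is holomorphic in $(q,w)$, so $f^*dV$ has bounded density.

In each case the density of $\Xi$ is bounded. ∎

## 4. The cusps: proof of Proposition A

Let $B$ be the Killing form of $\mathfrak g$. For $z\in D$, let $\theta_z\in\operatorname{Ad}G$ be the Cartan involution, with eigenspaces $\mathfrak k_z$ and $\mathfrak p_z$. Let $H_z$ be the central element of $\mathfrak k_z$ that induces the complex structure on $\mathfrak p_z$. Put
$$\|x\|_z^2=-B(x,\theta_zx),\qquad\mu_x(z)=-B(x,H_z).$$
For $x,x'\in\mathfrak g$ we have the moment map identities
$$\frac d{ds}\Big|_0\log\frac{\exp(-isx)^*dV}{dV}(z)=\mu_x(z), \tag{2}$$
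$$\frac d{ds}\Big|_0\mu_x(\exp(-isx')z)=\tfrac12\bigl(B(x,x')-B(x,\theta_zx')\bigr). \tag{3}$$
Indeed, both sides of (2) are linear in $x$ and invariant under the stabilizer of $z$. Both equal $2\dim D_v$ on the $v$-component of $H_z$, so they agree. For (3), the derivative of $H_z$ in a direction $\xi\in\mathfrak p_z$ is $[\xi,H_z]$. Taking $\xi=-[H_z,x']$ gives the $\mathfrak p_z$-component of $x'$.

**Lemma 4.1.** *Let $u,u'\in\mathcal N$ and $z\in D$.*

1. *$\exp(iu)D\subset D$ and $(\operatorname{ad}u)^3=0$.*
2. *$\mu_{u_v}(z)\ge0$ and $\|u_v\|_z^2\le\frac2N\mu_{u_v}(z)^2$ for every $v$.*
3. *$B(u,u')\le0$. If $B(u,u')=0$, then $[u,u']=0$.*

*Proof.* We may work in one factor. Part (1) follows from the Siegel realization, in which $U_v$ is the top piece of a grading of $\mathfrak g_v$ in degrees $-2,\dots,2$.

Let $o$ be a point at which $\Phi$ is the Jordan identity. For $u,u'\in U_v$ we have $B(u,u')=0$. Applying (2) and (3) to the density $\det(\Phi)^{-N}$ gives
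$$\mu_u(o)=N\operatorname{tr}u,\qquad -B(u,\theta_ou')=2N\operatorname{tr}(u\circ u').$$
To prove (2) of the lemma, conjugate $u$ into $\overline\Omega_v$, move $z$ to $o$ by $Q_v$, and use $\operatorname{tr}(u^2)\le(\operatorname{tr}u)^2$.

For $u,u'\in\overline\Omega_v$, self-duality of the cone gives $B(u,\operatorname{Ad}(g)u')\le0$ for all $g\in Q_v\theta_oQ_v$. This big cell is dense in $G_v$, which proves the inequality in part (3). If $B(u,u')=0$, then $g\mapsto B(u,\operatorname{Ad}(g)u')$ has a maximum at $g=1$. Its derivative there vanishes, which says that $[u,u']=0$. ∎

The next lemma plays the role of a Margulis lemma, and it improves as the dimension grows. Bakker and Tsimerman [BT] used a uniform bound on cusp neighbourhoods in a similar way for ball quotients.

**Lemma 4.2.** *If $u,u'\in\mathcal U$ and $B(u,u')\ne0$, then $\mu_u(z)\mu_{u'}(z)\ge Nd^2/8$ for all $z\in D$.*

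*Proof.* The group $\Gamma\cap G$ preserves an $\mathcal O_F$-lattice in $\mathfrak g_{\mathbb Q}$. So does $2\operatorname{ad}u=2(\gamma-1)-(\gamma-1)^2$, where $\gamma=\exp\operatorname{ad}u$. The same holds for $u'$. Hence the numbers $4B(u_v,u'_v)$ are the conjugates of a nonzero integer of $F$. By the arithmetic–geometric mean inequality, Lemma 4.1(2) and Cauchy–Schwarz,
$$d\le\sum_v|4B(u_v,u_v')|^{1/2}\le\sum_v\Bigl(\tfrac8N\mu_{u_v}\mu_{u'_v}\Bigr)^{1/2}\le\Bigl(\tfrac8N\mu_u\mu_{u'}\Bigr)^{1/2}.\qquad∎$$

**Definition of $\varphi$.** Call a finite set $S\subset\mathcal U$ *admissible* if its elements are pairwise $B$-orthogonal. They then commute. For $t\in\mathbb R_{\ge0}^S$ put $g_t=\exp(-i\sum t_uu)$, and let
$$T_S(z)=\{t:g_tz\in D\}.$$
This set is open in $\mathbb R^S_{\ge0}$. By Lemma 4.1(1) it is stable under decreasing coordinates.

It is also bounded. Otherwise, for some $u\in S$, the entire curve $\zeta\mapsto\exp(\zeta u)z$ would lie in $D$, and so would be constant. This is impossible, because $\mathfrak k_z$ contains no nonzero nilpotent element.

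For $t\in T_S(z)$ put $\Psi(z,t)=\log(g_t^*dV/dV)(z)$. Cartan involutions preserve $\mathcal N$, so (2), (3) and Lemma 4.1(3) give
$$\frac{\partial\Psi}{\partial t_u}(z,t)=\mu_u(g_tz)\ge\mu_u(z)\ge0. \tag{4}$$
The same computation for a single $u\in\mathcal N$ proves the first inequality of Proposition A. Define
$$\varphi_S(z)=\inf_{t\in T_S(z)}\Bigl(\Psi(z,t)-A\sum_ut_u\Bigr),\qquad\varphi=\inf_{S\text{ admissible}}\varphi_S .$$
Each $\varphi_S$ is finite and non-positive. By construction, $\varphi$ is $\Gamma$-invariant and satisfies the second inequality of Proposition A.

**Each $e^{\varphi_S}dV$ is psh.** Allow complex $t$, and consider
$$\mathcal W=\{(z,t)\in D\times\mathbb C^S:\operatorname{Re}t_u>0\text{ for all }u,\ g_tz\in D\}.$$
The map $(z,t)\mapsto(z,t,g_tz)$ identifies $\mathcal W$ with a closed submanifold of $D\times\{\operatorname{Re}t>0\}\times D$. So $\mathcal W$ is pseudoconvex. Its fibres over $D$ are connected tubes.

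The logarithm of the density of $g_t^*dV$ at $z$, minus $A\sum\operatorname{Re}t_u$, is plurisubharmonic in $(z,t)$. It is independent of $\operatorname{Im}t$, because $dV$ is $G$-invariant. Kiselman's minimum principle [Ki] says that the fibrewise infimum of such a function is plurisubharmonic. That infimum is the logarithm of the density of $e^{\varphi_S}dV$.

**Locally, $\varphi$ equals a single $\varphi_S$.** Fix $z_0$ and let $S_0=\{u\in\mathcal U:\mu_u(z_0)\le2A\}$. This set is finite by Lemma 4.1(2) and discreteness. It is admissible by Lemma 4.2, since $4A^2<Nd^2/8$.

By Lemma 4.1(2) and the continuity of $H_z$, there is a neighbourhood of $z_0$ on which $\mu_u(z)\ge\frac12\mu_u(z_0)$ for all $u\in\mathcal N$. There we have $\mu_u(z)>A$ for every $u\in\mathcal U\smallsetminus S_0$. By (4), setting $t_u=0$ for such $u$ does not increase $\Psi-A\sum t_u$. So on this neighbourhood $\varphi_S=\varphi_{S\cap S_0}\ge\varphi_{S_0}$ for every admissible $S$, and therefore $\varphi=\varphi_{S_0}$. This proves Proposition A. ∎

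## 5. The fixed loci: proof of Proposition B

Call $\gamma\in\Gamma\smallsetminus\{1\}$ *bad* if it has finite order and age less than $1$. We may assume that bad elements exist, since otherwise any nonzero cusp form will do. Throughout, $n$ is large, and $C,C_1,C_2,c_0,\alpha$ are positive absolute constants.

We shall show that wide tubes around the fixed loci overlap little. The fixed loci then have very small total volume, and a dimension count produces $\Theta$.

### Step 1. Bad elements give projectors

By Lemma 3.1, a bad $\gamma$ has fewer than $m_0$ tangent eigenvalues different from $1$. If $\gamma$ acted nontrivially on $F$, it would permute the factors $D_v$ without fixing any, and its tangent trace would be $0$. So $\gamma$ is $F$-linear, and hence nontrivial on every factor. Thus $d<m_0$, and by (1) the $\mathfrak g_v$ are classical with large absolute rank.

Consider the action on the tangent space of one factor.

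- On $\operatorname{Sym}^2\mathbb C^r$ or $\bigwedge^2\mathbb C^r$ the eigenvalues have the form $\alpha_i\alpha_j$. For at least three indices $i$ we have $\alpha_i\alpha_j=1$ for all $j\ne i$. Then the action is trivial, so these types do not occur.
- On $\operatorname{Hom}(\mathbb C^p,\mathbb C^q)$ with $p\le q$, a map involving transposition has $p=q$ and trace of modulus at most $p$, so it does not occur. Otherwise the eigenvalues are $\beta_j/\alpha_i$. Some $\beta_j$ equals all the $\alpha_i$, and we can scale so that all $\alpha_i=1$.
- In the orthogonal case the action is $\zeta b$, with $|\zeta|=1$ and $b$ real orthogonal. The eigenvalue $\zeta^{-1}$ of $b$ has multiplicity greater than half the dimension, so $\zeta=\pm1$.

Thus $D_v$ is the space of maximal negative subspaces of a space $V_v$ of dimension $\ell$. Either all $V_v$ are real quadratic with two negative squares, or all are complex Hermitian with $p_v$ negative squares. Put $p_v=1$ in the quadratic case.

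On $D_v$, the element $\gamma$ is induced by an isometry $g_v$ for which $R_v=\operatorname{im}(g_v-1)$ is positive definite. The fixed locus consists of the negative subspaces orthogonal to the $R_v$. Its codimension is $\sum p_v\dim R_v<m_0$. In particular,
$$n\le m_0\ell. \tag{5}$$

By Weil's description of the classical groups [KMRT, §26], $\mathfrak g_{\mathbb Q}$ comes from a simple algebra with involution $(\mathcal A,*)$ such that $\mathcal A\otimes_{\mathbb Q}\mathbb R=\prod\operatorname{End}(V_v)$. Moreover $\gamma$ extends to $\mathcal A$. By Skolem–Noether, it is conjugation by some $g\in\mathcal A^\times$.

The reduced characteristic polynomial of $g$ has a unique root of multiplicity greater than $\ell/2$. That root lies in the centre of $\mathcal A$. After dividing by it, we have $g=(g_v)$ and $g^{m_0}=1$. So the orthogonal projector onto $\bigoplus R_v$ is rational:
$$P=1-\frac1{m_0}\sum_{j=0}^{m_0-1}g^j\in\mathcal A .$$
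Let $\mathcal P$ be the set of these projectors, and write $D_P=\operatorname{Fix}(\gamma)$.

The group
$$\tilde\Gamma=\{g\in\mathcal A:g^*g=1,\ \operatorname{Nrd}(g)^{m_0}=1,\ \operatorname{Ad}g\in\Gamma\}$$
is arithmetic. By Borel density, its $\mathbb Z$-span $\mathcal O$ is an order in $\mathcal A$. This order is stable under $*$ and contains every $m_0P$. Put
$$\Lambda_P=\mathcal O\,m_0P\ \subset\ E_P:=\bigoplus_v\operatorname{Hom}(R_v,V_v).$$
This is a lattice of rank at most $2m_0\ell$. It is integral for the form $(y,y')=\sum_v\operatorname{tr}_{\mathbb R}(y_v^*y_v')$, which has fewer than $2m_0$ negative squares.

A point $z\in D$ gives a positive definite norm on each $V_v$, by changing the sign on the negative subspace. It thereby gives a norm on $E_P$, namely
$$|y|_z^2=(y,y)+2|y_-|_z^2,$$
where $y_-$ is the component of $y$ with values in the negative subspaces. Normalize the metric on $D$ by $|\xi|^2=\sum\operatorname{tr}(\xi_v^2)$ for $\xi\in\mathfrak p_z$. Then $|\cdot|_z\le e^{\operatorname{dist}(z,z')}|\cdot|_{z'}$.

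Fix a neat finite-index subgroup $\Gamma'\subset\tilde\Gamma$ inside $\prod\mathrm{SU}(V_v)$ or $\prod\mathrm{SO}(V_v)^0$. It has finitely many orbits on $\mathcal P$, because an arithmetic group has finitely many conjugacy classes of torsion elements.

The centralizer $\Gamma'_P$ of $P$ acts trivially on the definite spaces $R_v$, by Kronecker's theorem and neatness. It is therefore an irreducible arithmetic lattice in $H_P=\prod\mathrm{SU}(R_v^\perp)$ or $\prod\mathrm{SO}(R_v^\perp)^0$. Put $X'=\Gamma'\backslash D$ and $Z_P=\Gamma'_P\backslash D_P$.

### Step 2. Short vectors are rare

**Lemma 5.1.** *There is $C_1$ with the following property. Put $\delta=e^{-C_1\ell}$ and*
$$D_P^\flat=\{x\in D_P:|y|_x\ge\delta\text{ for all }y\in\Lambda_P\smallsetminus\{0\}\}.$$
*Then $\Gamma'_P\backslash D_P^\flat$ has at least half the volume of $Z_P$.*

*Proof.* We use the following case of the Kleinbock–Margulis theorem [KM, Proposition 3.2 and Theorem 5.2].

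> Let $\Lambda$ be a Euclidean lattice of rank $r$. Let $u_t$ be a unipotent one-parameter group such that $|u_tw|^2$ has degree at most $b$ for every $w$ in the exterior algebra. Suppose that every nonzero subgroup $\Lambda'\subset\Lambda$ satisfies $\sup_{[0,T]}\operatorname{covol}(u_t\Lambda')\ge1$. Then the set of $t\in[0,T]$ for which $u_t\Lambda$ has a nonzero vector shorter than $\varepsilon$ has measure at most $C^r\varepsilon^\alpha T$. Here $C$ and $\alpha$ depend only on $b$.

Fix the norm attached to one point of $D_P$. Take $u_t=1+t\nu\in H_P$, where each $\nu_v$ has square zero and real rank $2$. Then $\nu$ has rank less than $2m_0$ on $E_P$, so we can take $b=4m_0$.

Let $w$ be the wedge product of a basis of a nonzero subgroup $\Lambda'\subset\Lambda_P$.

Suppose first that $H_P$ fixes $w$. Then $\Lambda'\otimes\mathbb R$ is an $H_P$-submodule of $E_P$. It is therefore the orthogonal sum of a subspace of $\bigoplus\operatorname{End}(R_v)$ and of spaces $J_v\otimes R_v^\perp$ with $J_v\subset R_v^*$. Since the $R_v$ are definite, it is nondegenerate. So the Gram determinant of $\Lambda'$ is a nonzero integer, and $|w|\ge1$.

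Suppose next that $H_P$ does not fix $w$. The conjugates of $u_t$ generate $H_P$. So for almost every $h\in H_P$, the polynomial $u_thw$ is nonconstant, and hence unbounded.

For a given $h$, only finitely many $w$ have $|hw|<1$. Thus, for almost every $h$, the lattice $h\Lambda_P$ satisfies the hypothesis above for all large $T$.

By Moore's theorem, $u_t$ is ergodic on $H_P/\Gamma_P'$. By Birkhoff's theorem, the proportion of $h$ for which $h\Lambda_P$ has a nonzero vector shorter than $\delta$ is at most $C^{2m_0\ell}\delta^\alpha$. This is at most $\frac12$ for a suitable $C_1$. ∎

### Step 3. Tubes overlap little

Let $\mathcal T_P(\rho)\subset D$ be the image, under the normal exponential map of $D_P$, of the vectors of length at most $\rho$ based in $D_P^\flat$.

**Lemma 5.2.** *There is $C_2$, independent of $\rho$, such that the following holds for $\ell$ large in terms of $\rho$. Every $z\in D$ lies in at most $e^{C_2\ell}$ of the sets $\mathcal T_P(\rho)$, $P\in\mathcal P$.*

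*Proof.* Let $I=\{P:z\in\mathcal T_P(\rho)\}$, and fix a place $v$. Each $P$ gives a non-isotropic Plücker vector of $R_v$ in $\bigoplus_{c<m_0}\bigwedge^cV_v$. Choose a maximal subset $I_0\subset I$ whose Plücker vectors are pairwise orthogonal. Then $|I_0|\le\ell^{m_0}$.

For each $P\in I$ there is $P_0\in I_0$ whose Plücker vector is not orthogonal to that of $P$. Then $PP_0$ and $P$ have the same image at $v$. Since $\mathcal A$ embeds in $\operatorname{End}(V_v)$, the projector $P$ is determined by
$$y=m_0^2PP_0\in\Lambda_{P_0}.$$
Comparing the norm at $z$ with the norms at the nearest points of $D_P$ and $D_{P_0}$ gives $|y|_z\le T:=Ce^{3\rho}$. Moreover, nonzero vectors of $\Lambda_{P_0}$ have $z$-norm at least $\delta'=\delta e^{-\rho}$.

It remains to count the vectors $y\in\Lambda_{P_0}$ with $|y|_z\le T$. The components $y_-$ lie in a space of dimension less than $2m_0$. So we can divide these vectors into at most $(CT/\delta')^{2m_0}$ classes, in each of which the $y_-$ differ by at most $\delta'/2$. For distinct $y,y'$ in one class,
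$$(y-y',y-y')\ge\delta'^2-2(\delta'/2)^2>0 .$$
This number is therefore an integer between $1$ and $s=\lfloor4T^2\rfloor$.

Now use the classical polynomial argument for sets with few distances. For each $y$ in the class, the polynomial
$$x\longmapsto\prod_{j=1}^s\bigl((x-y,x-y)-j\bigr)$$
is nonzero at $y$ and vanishes at the other members of the class. So these polynomials are linearly independent, and the class has at most $(2m_0\ell+1)^{2s}$ elements. Altogether,
$$|I|\le\ell^{m_0}\,(CTe^\rho)^{2m_0}\,e^{2m_0C_1\ell}\,(2m_0\ell+1)^{2s}.$$
For fixed $\rho$, the factors other than $e^{2m_0C_1\ell}$ grow polynomially in $\ell$. Take $C_2=2m_0C_1+1$. ∎

### Step 4. The fixed loci have small degree

Put $\deg Z_P=\int_{Z_P}\omega^{\dim Z_P}$.

**Lemma 5.3.** *If $n$ is large in terms of $a$, then*
$$(1+a)^n\sum_{P\in\Gamma'\backslash\mathcal P}\deg Z_P<\deg X'.$$

*Proof.* Let $\xi$ be a unit normal vector to $D_P$ at $x$. The Jacobi operator $(\operatorname{ad}\xi)^2$ on $\mathfrak p_x$ commutes with conjugation by $1-2P$. It therefore preserves the tangent and normal spaces of $D_P$.

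Write its eigenvalues as $\lambda_i^2$. Then $0\le\lambda_i\le2$, and
$$\sum\lambda_i^2=\tfrac12B(\xi,\xi)\ge\tfrac12(\ell-2).$$
There are fewer than $2m_0$ normal directions. So the tangential $\lambda_i$ have sum at least $(\ell-2)/4-4m_0\ge\ell/5$.

The normal exponential map of $D_P$ is a diffeomorphism onto $D$. Its Jacobian at $t\xi$ is
$$\prod_{\text{tangential}}\cosh(t\lambda_i)\prod_{\text{normal}}\frac{\sinh(t\lambda_i)}{t\lambda_i}\ \ge\ 4^{-n}e^{t\ell/5}.$$
Take $\rho\ge2$ and integrate over $\rho-1\le t\le\rho$. By Lemma 5.1,
$$\operatorname{vol}(\Gamma'_P\backslash\mathcal T_P(\rho))\ge c_0\,4^{-n}e^{(\rho-1)\ell/5}\operatorname{vol}(Z_P).$$
By Lemma 5.2 and unfolding, the sum of the left sides over $\Gamma'\backslash\mathcal P$ is at most $e^{C_2\ell}\operatorname{vol}(X')$.

For large $\ell$, the form $\omega$ is the Kähler form of our metric multiplied by a constant that is at least $1$. Hence $\deg Z_P/\deg X'\le\operatorname{vol}(Z_P)/\operatorname{vol}(X')$. Using (5), we obtain
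$$(1+a)^n\sum_P\frac{\deg Z_P}{\deg X'}\le c_0^{-1}(4+4a)^{m_0\ell}\,e^{(C_2-(\rho-1)/5)\ell}.$$
Choose $\rho$ large in terms of $a$, and then $\ell$ large. The right side is then less than $1$. By (5), $\ell$ is large whenever $n$ is. ∎

### Step 5. Counting conditions

Let $Z=Z_P$ have dimension $r$, and let $\mathcal C$ be the bundle on $Z$ induced by the conormal bundle of $D_P$. Suppose that a cusp form of weight $k$ for $\Gamma'$ vanishes to order at least $j$ along $D_P$. Its $j$-th Taylor coefficient is a section of $K_D^k\otimes\operatorname{Sym}^j\mathcal C$ on $Z$, and it is bounded by Cauchy's estimates. It therefore extends to Mumford's canonical extension [Mu] on a smooth projective toroidal compactification $\bar Z$. Write $L$ and $\mathcal C$ for the extensions of $K_D|_Z$ and $\mathcal C$.

Since $D_P$ is totally geodesic, $\mathcal C$ and $\Omega^1_Z$ are direct summands of $\Omega^1_D|_Z$. So they are Griffiths semipositive. Their metrics have logarithmic growth [Mu], so the induced currents on the projectivized extensions have zero Lelong numbers. The extensions are therefore nef, by Demailly's regularization theorem. In particular $L$ and $L-c_1(\mathcal C)$ are nef.

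Let $\mathbb P=\mathbb P(\mathcal C\oplus\mathcal O_{\bar Z})$, which has dimension $n$, and let $\zeta$ be its nef tautological class. Vanishing to order at least $ak$ along $D_P$ imposes at most
$$\sum_{j\le ak}h^0(\bar Z,L^k\otimes\operatorname{Sym}^j\mathcal C)=h^0(\mathbb P,k(L+a\zeta))=(L+a\zeta)^n\frac{k^n}{n!}+o(k^n)$$
linear conditions.

Let $s_i(\mathcal C)$ be the $i$-th complete symmetric function of the Chern roots. The class $c_1^i-s_i$ is a non-negative combination of Schur classes. By Fulton–Lazarsfeld positivity for nef bundles [La, Ch. 8],
$$\zeta^{n-r+i}L^{r-i}=s_i(\mathcal C)L^{r-i}\le c_1(\mathcal C)^iL^{r-i}\le L^r=\deg Z .$$
Hence $(L+a\zeta)^n\le(1+a)^n\deg Z$.

On the other hand, $\dim S_k(\Gamma')=\deg X'\cdot k^n/n!+o(k^n)$ by [Mu]. By Lemma 5.3, for large $k$ there is a nonzero cusp form of weight $k$ for $\Gamma'$ that vanishes to order at least $ak$ along every $D_P$.

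The family of the $D_P$ is $\Gamma$-invariant. So the product of the translates of this form, over the cosets of the image of $\Gamma'$ in $\Gamma$, is the required $\Theta$. This proves Proposition B, and with it Theorem 1 and the Main Theorem. ∎
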